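\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\RR}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\title{Prime orbit theorems for all rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the prime number theorem for every rational map of degree at least two, with no assumption on its critical orbits or periodic points. Periodic orbits are ordered by the sums of an eventually positive $C^2$ potential $\phi$. The dynamical zeta function has a non-vanishing meromorphic extension to $\Re(s)>s_0/2$, where $s_0$ is the zero of the pressure, and the number of orbits is asymptotic to the logarithmic integral exactly when $\phi$ is not lattice. If the Julia set is connected, there is an exponential error term if and only if $\phi$ is not co-homologous to a constant. For an arbitrary Julia set and real-analytic $\phi$, there is one if and only if $\phi$ is not co-homologous to a locally constant function.
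\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and motivations}

The number of primes up to $y$ is asymptotic to $\Li(y)=\int_2^y\dd u/\log u$. One proves this by continuing the Riemann zeta function to its line of convergence, and the error depends on how much further one can go without meeting a zero. The same scheme works in geometry and dynamics, with primitive closed orbits in place of primes. If $\pi(T)$ counts the orbits of length at most $T$, a \emph{Prime Orbit Theorem} asserts that $\pi(T)\sim\Li(e^{hT})$ for some $h>0$. It has an \emph{exponential error term} if the two sides differ by $O(e^{(h-\delta)T})$ for some $\delta>0$.

H.~Huber \cite{Hu61} proved the stronger statement for compact hyperbolic surfaces. The weaker one is due to G.~A.~Margulis \cite{Ma04} in variable negative curvature, and to W.~Parry and M.~Pollicott \cite{PP90} for weak-mixing Axiom~A flows. M.~Pollicott and R.~Sharp \cite{PS98} derived exponential error terms for negatively curved surfaces from the estimates of D.~Dolgopyat \cite{Do98}.

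In complex dynamics, F.~Naud \cite{Na05} treated the polynomials $z^2+c$ with $c<-2$, and H.~Oh and D.~Winter \cite{OW17} treated hyperbolic rational maps. Both order orbits by their multipliers. Z.~Li and T.~Zheng \cite{LZ18,LZ23} allowed critical points in the Julia set. They order orbits by the sums of an eventually positive H\"older potential, and work with high iterates of expanding Thurston maps, a class that contains the postcritically-finite rational maps with empty Fatou set. Their error term requires a strong non-integrability condition. For Latt\`es maps and smooth potentials they show that this condition only excludes potentials co-homologous to a constant. They leave open whether the same is true for the other rational maps in their class, and they propose the extension to more general rational maps \cite[Subsections~1.2 and~1.3]{LZ18}.

All of these results use expansion and finite Markov partitions. A general rational map has neither. Its critical orbits may be dense, it may have Cremer points or rotation domains, and it may be infinitely renormalizable. Counting by multipliers need not even make sense: the Feigenbaum polynomial has infinitely many cycles with bounded multipliers. Counting by an eventually positive potential always makes sense. The earlier results in this generality that we know concern equidistribution, either of unweighted periodic points (M.~Lyubich \cite{Ly83}, with a rate by T.~Gauthier and G.~Vigny \cite{GV25}), or of suitably selected weighted repelling points (F.~Bianchi and T.-C.~Dinh \cite{BD1}).

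\subsection{Main results}

Let $f\colon\hC\to\hC$ be a rational map of degree $d\geq2$ with Julia set $J$, and let $\phi\colon\hC\to\R$. Write $S_n\phi=\sum_{j<n}\phi\circ f^j$. We call $\phi$ \emph{eventually positive} if $S_n\phi>0$ on $J$ for all large $n$. For such a continuous $\phi$ there is a unique $s_0>0$ at which the topological pressure $P(f|_J,-s_0\phi)$ vanishes.

For a primitive periodic orbit $\tau\subseteq J$ put $\ell(\tau)=\sum_{x\in\tau}\phi(x)$, and let $\pi(T)$ be the number of such orbits with $\ell(\tau)\leq T$. Only finitely many periodic orbits lie outside $J$, so omitting them is harmless. The \emph{dynamical zeta function} is
\[
\zeta(s)=\prod_\tau\bigl(1-e^{-s\ell(\tau)}\bigr)^{-1}=\exp\sum_{n\geq1}\frac{Z_n(s)}n,\qquad Z_n(s)=\sum_{x\in J,\ f^n(x)=x}e^{-sS_n\phi(x)}.
\]
We say that $\phi$ is \emph{co-homologous} to $\psi\in C(J)$ if $\phi=\psi+\beta\circ f-\beta$ on $J$ for some real $\beta\in C(J)$. It is \emph{lattice} if $\psi$ can be chosen with values in $a\Z$ for some $a>0$. When $J$ is connected, this means that $\phi$ is co-homologous to a constant.

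\begin{theorem}[Meromorphic extension of the zeta function]\label{thmZeta}
Let $f$ be a rational map of degree at least $2$, and let $\phi\in C^2(\hC)$ be eventually positive. Then $\zeta$ converges for $\Re(s)>s_0$ and extends to a non-vanishing meromorphic function on $\Re(s)>s_0/2$. It has a simple pole at $s_0$, and it has another pole on the line $\Re(s)=s_0$ if and only if $\phi$ is lattice.
\end{theorem}

\begin{theorem}[Prime Orbit Theorem for rational maps]\label{thmPOT}
For $f$ and $\phi$ as in Theorem~\ref{thmZeta}, we have $\pi(T)\sim\Li(e^{s_0T})$ as $T\to+\infty$ if and only if $\phi$ is not lattice.
\end{theorem}

\begin{theorem}[Exponential error term]\label{thmError}
Let $f$ and $\phi$ be as in Theorem~\ref{thmZeta}, and consider the statement
\begin{equation}\label{eqError}
\pi(T)=\Li\bigl(e^{s_0T}\bigr)+O\bigl(e^{(s_0-\delta)T}\bigr)\qquad\text{for some }\delta>0.
\end{equation}
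\begin{enumerate}
\item[(i)] If $J$ is connected, then \eqref{eqError} holds if and only if $\phi$ is not co-homologous to a constant.
\item[(ii)] If $\phi$ is real-analytic near $J$, then \eqref{eqError} holds if and only if $\phi$ is not co-homologous to a locally constant function on $J$.
\item[(iii)] In all cases, \eqref{eqError} holds unless $\phi$ is co-homologous to a continuous function whose range has Lebesgue measure zero.
\end{enumerate}
\end{theorem}

For example, \eqref{eqError} holds for $z^2+c$, for every $c$ in the Mandelbrot set, as soon as $\phi$ has different averages over two cycles in $J$.

\begin{rem}
For $C^2$ potentials, Theorem~\ref{thmError} settles both problems from \cite{LZ18} recalled above, and no passage to an iterate is needed. We do not treat potentials that are only H\"older or $C^1$, nor Thurston maps that are not rational. The constant $\delta$ is not explicit.
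\end{rem}

\subsection{Plan of the paper}

There are four main obstacles.

\begin{enumerate}
\item[(i)] The Ruelle operator does not preserve a H\"older class. We let it act on the Sobolev space $W^{1,2}(\hC)$, where conformal invariance of the Dirichlet integral replaces expansion and produces the line $\Re(s)=s_0/2$. Sobolev spaces were used for transfer operators of rational maps by N.~Makarov and S.~Smirnov \cite{Sm96,MS00}, and in \cite{DS10,BD2}.

\item[(ii)] There is no coding that matches periodic points with preimages. We obtain a trace formula from the Poincar\'e--Lelong formula instead, in the spirit of the kneading operators of \cite{BKRS97}. This requires that $f^n$ never be extremely close to the identity, which we prove by a Wiman--Valiron argument \cite{Ha74} from the fact that a translate of $f^n$ has $O(n)$ attracting fixed points. That count goes back to P.~Fatou and is used for related volume estimates in \cite{Vol26}. L.~Geyer \cite{Ge26} exploits the $O(n)$ critical values of $f^n$ to a similar end.

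\item[(iii)] D.~Dolgopyat's argument uses uniform contraction and a doubling measure. We follow the idea of O.~Khalil \cite{Kh23} (see also \cite{BKS24}) of obtaining cancellation from the flattening of measures under convolution, and we give a short direct proof of the flattening statement that we need.

\item[(iv)] Non-integrability has to be derived from a cohomological condition, on a set $J$ that need not be locally connected. We use the Morse--Sard theorem in the $C^2$ case and Alexander duality in the analytic case.
\end{enumerate}

Sections~\ref{sctNotation} to~\ref{sctAssumptions} contain notation, known results, and normalizations. Section~\ref{sctBackward} shows that most backward orbits contract. Section~\ref{sctNI} deals with (iv), and Section~\ref{sctRuelle} with (i). Section~\ref{sctTrace} deals with (ii) and proves Theorems~\ref{thmZeta} and~\ref{thmPOT}. Section~\ref{sctDolgopyat} deals with (iii) and proves Theorem~\ref{thmError}.

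\section{Notation}\label{sctNotation}

The sphere carries the round metric of area $1$, with area measure $\omega$, Laplacian $\Delta$, and discs $B(x,r)$. The norms $\norm{\cdot}_p$ refer to $\omega$. We write $[z,a]=|z-a|(1+|z|^2)^{-1/2}(1+|a|^2)^{-1/2}$. The spherical derivative is $|f'|$, and $\Lambda\geq2$ is an upper bound for it. The space $H=W^{1,2}(\hC)$ consists of complex-valued functions and has norm $\norm{u}_H^2=\norm{u}_2^2+\norm{\nabla u}_2^2$.

Let $V_n$ be the set of critical values of $f^n$. These sets increase with $n$, and $V_n$ has at most $(2d-2)n$ points. Their union is $V_\infty$. The push-forward $f_*u(x)=\sum_{f(y)=x}\deg_f(y)u(y)$ satisfies $\int f_*u\,\omega=\int u|f'|^2\omega$. The \emph{Ruelle operator} is $\RR_su=f_*(e^{-s\phi}u)$. With $w_n=e^{-sS_n\phi}$ we have $\RR_s^nu=f^n_*(w_nu)$.

The positive constants $C$, $c$, $\delta$, $\gamma$ may change from line to line. They may depend on $f$, $\phi$, and parameters already fixed.

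\section{Preliminaries}

\subsection{Thermodynamical formalism}

\begin{theorem}[M.~Denker, F.~Przytycki \& M.~Urba\'nski \cite{DU91,Pr90,DPU96}]\label{thmDPU}
Let $\psi$ be H\"older continuous on $J$ with $\sup\psi<P(f|_J,\psi)=0$, and put $\RR u=f_*(e^\psi u)$. There are a probability measure $m$ with support $J$ and a positive $h\in C(J)$ such that $m\circ\RR=m$, $\RR h=h$, $m(h)=1$, and $\RR^nu\to m(u)h$ uniformly for every $u\in C(J)$. If $u$ is H\"older continuous, then $(\RR^nu)$ is bounded in some H\"older norm, and the rate of convergence is $O(e^{-c\sqrt n})$.
\end{theorem}

The measure $m$ has no atoms. Indeed $m(\{y\})\leq\deg_{f^n}(y)e^{n\sup\psi}$, and $\deg_{f^n}(y)$ is bounded in $n$ because $J$ contains no periodic critical point.

For $\psi=-\log d$, we have $h=1$ and $m$ is the measure of maximal entropy $\mu_0$. The measure $\mu_0-\omega$ is the Laplacian of a continuous function \cite{DS10}, so it has finite energy, and
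\begin{equation}\label{eqMu0}
|\mu_0(u)|\leq C\norm{u}_H\qquad\text{for continuous }u\in H.
\end{equation}

\subsection{Julia sets}

We use the basic theory from \cite{Mi06} freely.

\begin{theorem}[W.~Bergweiler, A.~Eremenko \& S.~van~Strien \cite{BE09,ES11}]\label{thmCircle}
If a nonempty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.
\end{theorem}

If $J$ lies in a circle, we conjugate $f$ so that this circle is $\Sigma=\R\cup\{\infty\}$, and we put $E=\R$. Otherwise we put $\Sigma=\hC$ and $E=\C$. Since $J$ is perfect, inverse branches preserve $\Sigma$ near points of $J$. The differential along $\Sigma$ is denoted by $\dd_\Sigma$.

\begin{lemma}\label{lmCech}
For $A=\Z$ or $\R$, the only class in $\check H^1(J;A)$ fixed by $f^*$ is $0$.
\end{lemma}

\begin{proof}
Alexander duality identifies classes with finitely supported functions $\xi$ on the set of Fatou components, with values in $A$ and sum zero. The class of a rational function with no zeros or poles on $J$ corresponds to its number of zeros minus poles in each component. Hence $f^*\xi(U)=\deg(f|_U)\,\xi(f(U))$, and $\sum|f^*\xi|=d\sum|\xi|$.
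\end{proof}

\subsection{Inverse branches}

Fix two disjoint cycles of period at least $2$. A small disc misses one of them, and then so do its images under inverse branches. Koebe's theorem therefore gives $r_*>0$ with the following property. If $r\leq r_*$ and $g$ is a branch of some $f^{-n}$ on $B(x,2r)$, then on $B(x,r)$
\begin{equation}\label{eqKoebe}
|g'|\asymp|g'(x)|,\qquad r^2|g'|^2\leq C\omega\bigl(g(B(x,2r))\bigr),\qquad|\nabla^2(\phi\circ g)|\leq C|g'|/r,
\end{equation}
and $g(B(x,r))\supseteq B(g(x),cr|g'(x)|)$. Distinct branches of $f^{-n}$ on a disc have disjoint images.

\section{The Assumptions}\label{sctAssumptions}

Fix $\sigma_1\in(s_0/2,s_0)$. The following hypotheses are in force from now on.

\begin{assumptions}
The map $f$ is rational of degree $d\geq2$. The potential $\phi\in C^2(\hC)$ is positive on $\hC$, and there is $\rho\in(0,1)$ such that
\begin{equation}\label{eqRho}
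\norm{\RR_{2\sigma}^n1}_\infty\leq C\rho^{2n}\qquad\text{for }n\geq0\text{ and }\sigma\geq\sigma_1.
\end{equation}
We write $\RR=\RR_{s_0}$ and $\kappa=\frac14s_0\min_J\phi$. The objects $m$ and $h$ are given by Theorem~\ref{thmDPU} for $\psi=-s_0\phi$, and $\mu=hm$.
\end{assumptions}

There is no loss of generality. For large $N$, the function $S_N\phi/N$ is positive on $J$, co-homologous to $\phi$, and as regular as $\phi$, so we may replace $\phi$ by it. Changing $\phi$ outside a neighborhood of $J$ does not affect the theorems, so we may take $\phi>0$ everywhere.

By Theorem~\ref{thmDPU}, $\RR^n1$ is bounded on $J$. As $2\sigma_1>s_0$, there is $N$ with $\RR_{2\sigma_1}^N1<\frac12$ on $J$, hence on a neighborhood $W$ of $J$. Choose a neighborhood $W'$ of $J$ with $f(W')\subseteq W$. Increase $\phi$, keeping it unchanged near $J$, until $d^Ne^{-2\sigma_1\phi}<\frac12$ outside $W'$. Preimages of points outside $W$ lie outside $W'$, so now $\RR^N_{2\sigma_1}1<\frac12$ on $\hC$. This gives \eqref{eqRho}.

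\section{Backward orbits}\label{sctBackward}

Consider the Markov chain $X_0,X_1,\dots$ on $J$ that moves from $x$ to $y\in f^{-1}(x)$ with probability $\deg_f(y)e^{-s_0\phi(y)}h(y)/h(x)$. Its law with $X_0=x$ is $\PP_x$. Its transition operator $\mathcal{P}u=\RR(hu)/h$ preserves $\mu$, and $\mathcal{P}^nu\to\mu(u)$ uniformly for $u\in C(J)$. Starting from $y$, the chain follows a given branch $g$ of $f^{-j}$ with probability $\asymp e^{-s_0S_j\phi(g(y))}\leq e^{-4\kappa j}$.

Let $l\geq1$ and $r\leq r_*$, and let $D=B(x,2r)$ be disjoint from $V_l$. Given a backward orbit with $X_0\in D$, let $g_j$ be the branch of $f^{-j}$ on $D$ with $g_j(X_0)=X_j$, if there is one. The orbit \emph{fails at step $j$} if $j$ is the first index greater than $l$ for which $g_j$ does not exist or $\omega(g_j(D))>e^{-2\kappa j}$. It is \emph{good for $D$} if it never fails. The next lemma is a weighted form of a classical area argument \cite{Ly83,DU91}.

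\begin{lemma}\label{lmGood}
For $y\in J\cap D$, the $\PP_y$-probability of failing at step $j$ is at most $Ce^{-2\kappa j}$. If an orbit has not failed by step $n$, then on $B(x,r)$ we have $r|g_j'|\leq Ce^{-\kappa j}$ for $l<j\leq n$, and
\begin{equation}\label{eqGood}
r|\nabla(S_n\phi\circ g_n)|+r^2|\nabla^2(S_n\phi\circ g_n)|\leq Cl.
\end{equation}
Here $C$ depends only on $f$ and $\phi$.
\end{lemma}

\begin{proof}
If $g_{j-1}$ exists and $g_j$ does not, then $g_{j-1}(D)$ contains a critical value of $f$. This happens for at most $2d-2$ branches. At most $e^{2\kappa j}$ branches $g_j$ have too large an image. Each of these branches has probability at most $Ce^{-4\kappa j}$. The remaining claims follow from \eqref{eqKoebe} and $S_n\phi\circ g_n=\sum_{j=1}^n\phi\circ g_j$.
\end{proof}

Call a time $t$ \emph{$(l,r)$-good} if $B(X_t,2r)$ is disjoint from $V_l$ and $(X_{t+j})_{j\geq0}$ is good for this disc.

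\begin{lemma}\label{lmLD}
For each $\varepsilon>0$ there are $l$, $r$, $\delta$, $C$ such that, for all $x\in J$ and $T\geq1$, the $\PP_x$-probability that at least $\varepsilon T$ of the times $t<T$ are not $(l,r)$-good is at most $Ce^{-\delta T}$.
\end{lemma}

\begin{proof}
First consider the times $t<T$ for which $B(X_t,2r)$ misses $V_l$ but the orbit from $X_t$ fails, at step $j(t)$ say. Let $t_1$ be the first of them, and let $t_{i+1}$ be the first that is at least $t_i+j(t_i)$. Their total number is at most $\sum_ij(t_i)$. By the Markov property and Lemma~\ref{lmGood}, a given list $(t_i,j_i)_i$ occurs with probability at most $\prod_iCe^{-2\kappa j_i}$. Summing over lists, the expectation of $\exp(\kappa\sum_ij(t_i))$ is at most $(1+Ce^{-\kappa l})^T$. Fix $l$ so large that this is at most $e^{\kappa\varepsilon T/4}$. Then there are fewer than $\varepsilon T/2$ such times, except with probability $e^{-\kappa\varepsilon T/4}$.

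Since $\mu$ has no atoms, for small $r$ there is a continuous $\chi\geq0$ with $\mu(\chi)<\varepsilon/4$ that equals $1$ on the $2r$-neighborhood of $V_l$. Choose $k$ with $\mathcal{P}^k\chi<\varepsilon/4$, and put $U=\sum_{i<k}\mathcal{P}^i\chi$. Then $\chi=\mathcal{P}^k\chi+U-\mathcal{P}U$. So $\sum_{t<T}\chi(X_t)$ is at most $\varepsilon T/4+C$ plus a martingale with bounded increments, and Azuma's inequality finishes the proof.
\end{proof}

\section{Non-integrability}\label{sctNI}

In this section we define non-integrability, turn it into a quantitative estimate, and describe the potentials for which it fails.

\subsection{Definition and non-concentration}

Let $x\in J\setminus V_\infty$. Each backward orbit of $x$ is followed by germs $g_j$ of inverse branches. Put
\[
\Xi_t=\sum_{j=1}^t\dd_\Sigma(\phi\circ g_j)(x),\qquad D_t=|g_t'(x)|\geq\Lambda^{-t}.
\]
For every $l$, some disc about $x$ misses $V_l$. By Lemma~\ref{lmGood}, almost every orbit is good for one of these discs, so $\Xi=\lim\Xi_t$ exists almost surely.

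\begin{definition}
The potential $\phi$ is \emph{integrable} if $\Xi$ is $\PP_x$-almost surely constant for every $x\in J\setminus V_\infty$. Otherwise it is \emph{non-integrable}.
\end{definition}

Differences of values of $\Xi$ are derivatives of the temporal distance functions of \cite{Do98,LZ18}.

Orbits of $x$ that are good for a fixed disc $B(x,2r)$ can be \emph{transported} to any $y\in J\cap B(x,r)$, by replacing $g_j(x)$ with $g_j(y)$. By \eqref{eqGood}, this changes probabilities by a bounded factor. By Lemma~\ref{lmGood} and \eqref{eqKoebe}, the series
\begin{equation}\label{eqU}
\sum_{j\geq1}\bigl(\phi\circ g_j-\phi(g_j(x))\bigr)
\end{equation}
converges in $C^2(B(x,r))$, uniformly over these orbits.

\begin{prop}\label{propNC}
If $\phi$ is non-integrable, there are $C,\gamma>0$ such that $\PP_x(|\Xi_n-v|\leq\varrho)\leq C\varrho^\gamma$ for all $x\in J\setminus V_\infty$, all covectors $v$ at $x$, and all $\varrho\geq\Lambda^{-n}$.
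\end{prop}

\begin{proof}
\emph{Claim.} There is $p>0$ such that for each $A>0$ there is $k$ with $\PP_x(|\Xi_k-v|>AD_k)\geq p$ for all $x\in J\setminus V_\infty$ and all $v$.

Take a point $x_0$ where $\Xi$ is not almost surely constant. There are two sets of orbits of $x_0$, of positive probability and good for a common disc, on which the values of $\Xi$ are a positive distance apart. Transport gives a neighborhood $W$ of $x_0$ and $p_0,c_0>0$ with the following property. For $y\in W\cap J\setminus V_\infty$ and all large $t$, there are two events of $\PP_y$-probability at least $p_0$ on which $D_t\leq Ce^{-\kappa t}$ and the values of $\Xi_t$ are at least $c_0$ apart. Once $2ACe^{-\kappa t}<c_0$, the inequality $|\Xi_t-v|>AD_t$ holds throughout one of the two events.

As $\mu(W)>0$, there are $t_0$ and $p_1>0$ with $\PP_x(X_{t_0}\in W)\geq p_1$ for all $x\in J$. Inverse branches are conformal. So, given the first $t'$ steps, the inequality $|\Xi_{t'+t}-v|>AD_{t'+t}$ is the same inequality at time $t$ for the chain started at $X_{t'}$, with another $v$. The claim follows with $p=p_0p_1$.

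Take $l$ and $r$ from Lemma~\ref{lmLD} with $\varepsilon=p/4$. Let $T\leq n$, and suppose that $|\Xi_n-v|\leq\Lambda^{-T}$. At each good time $t<T$, \eqref{eqGood} gives $|\Xi_n-\Xi_t|\leq (Cl/r)D_t$. Hence $|\Xi_t-v|\leq AD_t$ with $A=1+Cl/r$. Outside an event of probability $Ce^{-\delta T}$, this inequality thus fails for fewer than $pT/4$ times $t<T$.

On the other hand, by the claim it fails at time $t+k$ with conditional probability at least $p$, given the first $t$ steps. Apply Azuma's inequality in each residue class modulo $k$. Outside an event of probability $Ce^{-\delta T}$, it fails for at least $pT/2$ times. Therefore $\PP_x(|\Xi_n-v|\leq\Lambda^{-T})\leq Ce^{-\delta T}$.
\end{proof}

\subsection{Integrable potentials}

\begin{theorem}\label{thmIntegrable}
Suppose that $\phi$ is integrable.
\begin{enumerate}
\item[(i)] It is co-homologous to a continuous function whose range has measure zero.
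\item[(ii)] If $\phi$ is real-analytic near $J$, it is co-homologous to a locally constant function.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Theta(x)$ be the almost sure value of $\Xi$ at $x\in J\setminus V_\infty$. Every finite backward orbit has positive probability. So for every local branch $g$ of $f^{-n}$,
\begin{equation}\label{eqTheta}
\Theta=g^*(\dd_\Sigma S_n\phi+\Theta)\qquad\text{on }J\setminus V_\infty.
\end{equation}
Fix $x_0\in J\setminus V_\infty$ and a disc about it for which the good orbits have positive probability. Let $v$ be the average of \eqref{eqU} over these orbits. On a smaller disc $D$ about $x_0$, the function $v$ has bounded $C^2$ norm, and transport shows that $\dd_\Sigma v=\Theta$ on $D\cap J\setminus V_\infty$. In case (ii) we can choose $D$ so that \eqref{eqU} converges uniformly in a complexification, and then $v$ is real-analytic. Fix $n_0$ with $f^{n_0}(D\cap J)=J$. By \eqref{eqTheta},
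\begin{equation}\label{eqThetaBound}
|\Theta(x)|\leq C\sum_g|g'(x)|,\qquad\text{summed over the branches $g$ of $f^{-n_0}$ at }x.
\end{equation}

\smallskip
(i) Put $F_j=d^{-j}f^j_*\phi-\mu_0(\phi)$. By Theorem~\ref{thmDPU} for $\psi=-\log d$ and interpolation of H\"older norms, $u=\sum_{j\geq1}F_j$ is H\"older continuous on $J$. We show that $\psi=\phi+u-u\circ f$ has null range.

The Cauchy--Schwarz inequality gives $\norm{\nabla F_j}_2\leq d^{-j/2}\norm{\nabla\phi}_2$. As $\mu_0(F_j)=0$, Poincar\'e's inequality and \eqref{eqMu0} give $\norm{F_j}_2\leq Cd^{-j/2}$. If $r\leq r_*$ and $B(x,2r)$ misses $V_j$, then by \eqref{eqKoebe} the $d^j$ branches of $f^{-j}$ satisfy
\begin{equation}\label{eqSumDeriv}
\sum_g|g'|\leq Cd^{j/2}/r\qquad\text{on }B(x,r).
\end{equation}
So the first two derivatives of $F_j$ on $B(x,r)$ are $O(d^{-j/2}r^{-2})$. By the $L^2$ bound, so is $F_j$ itself.

For small $\eta>0$ let $r_j=\eta d^{-j/10}$, and let $J_\eta$ be the set of $x\in J$ with $\operatorname{dist}(x,V_j)>r_j$ for all $j\geq1$. Choose smooth $\chi_j$ with $C^2$ norm $O(j^2r_j^{-2})$, equal to $0$ within distance $r_j/2$ of $V_j$ and to $1$ beyond distance $r_j$. Then $\chi_jF_j$ has $C^2$ norm $O(j^2d^{-j/2}r_j^{-4})$, which is summable. So $u_\eta=\sum\chi_jF_j$ lies in $C^2(\hC)$, and it equals $u$ on $J_\eta$.

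Let $x\in J_\eta$. Average \eqref{eqTheta} over the branches of $f^{-n}$, and use \eqref{eqThetaBound} and \eqref{eqSumDeriv}:
\[
\Bigl|\Theta(x)-\sum_{j=1}^n\dd_\Sigma F_j(x)\Bigr|\leq Cd^{-n/2}/r_{n+n_0}\longrightarrow0.
\]
Thus $\dd_\Sigma u_\eta=\Theta$ on $J_\eta$. By \eqref{eqTheta}, every point of $J_\eta\cap f^{-1}(J_\eta)$ is a critical point of the $C^2$ function $\phi+u_\eta-u_\eta\circ f$ on $\Sigma$, which equals $\psi$ there. Since $\dim\Sigma\leq2$, the Morse--Sard theorem shows that $\psi(J_\eta\cap f^{-1}(J_\eta))$ is null.

The sets $J_\eta$ increase as $\eta\downarrow0$. The set $N=J\setminus\bigcup_\eta J_\eta$ has Hausdorff dimension zero, because $\sum_jjr_j^t\to0$ as $\eta\to0$ for every $t>0$. Hence $N\cup f^{-1}(N)$ has dimension zero, and so has its image under the H\"older function $\psi$. This proves (i).

\smallskip
(ii) \emph{Claim.} Let $p\colon(\C,0)\to(\hC,y)$ be a non-constant holomorphic germ with $y\in J$, and let $U$ be a real-analytic germ at $0$. If the differential of $U$ along $p^{-1}(\Sigma)$ vanishes at all but countably many points of $p^{-1}(J)$, then $U$ is constant on $p^{-1}(J)$ near $0$.

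Nonempty relatively open subsets of $J$ are uncountable. If $\Sigma$ is a circle, then $p^{-1}(\Sigma)$ is a finite union of analytic arcs through $0$, and $U$ is constant on each arc along which $p^{-1}(J)$ accumulates at $0$. If $\Sigma=\hC$, Theorem~\ref{thmCircle} shows that a smooth function vanishing on $p^{-1}(J)$ has vanishing gradient there. By induction all derivatives of $U$ vanish at $0$. The claim follows.

Put $F=f^{n_0}$ and $\tilde v=v+S_{n_0}\phi$. By \eqref{eqTheta}, $\dd_\Sigma\tilde v=F^*\Theta$ on $D\cap J$, outside a countable set. Given $y\in J$, choose $z\in D\cap J$ with $F(z)=y$. If $\iota$ is a local deck transformation of $F$ at $z$, the claim shows that $\tilde v\circ\iota=\tilde v$ on $J$ near $z$. So $\tilde v=v_y\circ F$ on $J$ near $z$, for a continuous function $v_y$ on a neighborhood of $y$ in $J$, and $\dd_\Sigma v_y=\Theta$ outside a countable set.

At any point of its domain, $v_y$ becomes the restriction of a real-analytic function after the substitution $t\mapsto t^k$ in a local coordinate, for a suitable $k$ and all its multiples. The same holds for $v_y\circ f$. By the claim and \eqref{eqTheta}, the functions $v_y-v_{y'}$ and $\phi+v_y-v_{y'}\circ f$ are locally constant wherever they are defined. The first family is a \v Cech cocycle, and the second shows that its class in $\check H^1(J;\R)$ is fixed by $f^*$. By Lemma~\ref{lmCech} the class is zero. So there is $\beta\in C(J)$ with every $\beta-v_y$ locally constant, and $\phi+\beta-\beta\circ f$ is locally constant.
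\end{proof}

\section{Ruelle operators on the Sobolev space}\label{sctRuelle}

Throughout this section $\Re(s)\geq\sigma_1$.

\subsection{Basic inequalities}

The $L^2$ norm of a $1$-form $\alpha$ is conformally invariant. Together with \eqref{eqRho}, and the Cauchy--Schwarz inequality on the fibres of $f^n$, this gives
\begin{equation}\label{eqForms}
\norm{f^n_*(w_n\alpha)}_2\leq C\rho^n\norm{\alpha}_2,\qquad\norm{w_n(f^n)^*\alpha}_2\leq C\rho^n\norm{\alpha}_2.
\end{equation}
Also $|w_n|^2\leq(\RR^n_{2\Re(s)}1)\circ f^n$, and $\int|w_n|^2|(f^j)'|^2\omega=\int|w_{n-j}|^2\,\RR^j_{2\Re(s)}1\,\omega$. Hence
\begin{equation}\label{eqWeights}
\norm{w_n}_\infty\leq C\rho^n,\qquad\bigl\|w_n|(f^j)'|\bigr\|_2\leq C\rho^n\quad(0\leq j\leq n).
\end{equation}

\begin{lemma}\label{lmLY}
The operator $\RR_s$ is bounded on $H$, depends holomorphically on $s$, and has essential spectral radius at most $\rho$. Moreover,
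\begin{equation}\label{eqLY}
\norm{\nabla\RR_s^nu}_2\leq C\rho^n\norm{\nabla u}_2+C|s|\sum_{j<n}\rho^{n-j}\norm{\RR_s^ju}_2.
\end{equation}
\end{lemma}

\begin{proof}
For smooth $u$, the function $\RR_s^nu$ is continuous, and off the finite set $V_n$
\[
\dd\RR_s^nu=f^n_*(w_n\dd u)+f^n_*(u\,\dd w_n)=f^n_*(w_n\dd u)-s\sum_{j<n}f_*^{n-j}\bigl(w_{n-j}(\RR_s^ju)\,\dd\phi\bigr).
\]
So \eqref{eqLY} follows from \eqref{eqForms}. We also have $\norm{\RR_s^nu}_1\leq\Lambda^{2n}\norm{u}_1$. Poincar\'e's inequality and density now give boundedness on $H$, and holomorphy is clear from $\RR_su=f_*(e^{-s\phi}u)$. The middle expression above gives $\norm{\RR_s^nu}_H\leq C\rho^n\norm{u}_H+C_{n,s}\norm{u}_2$. Since $H$ embeds compactly in $L^2$, H.~Hennion's theorem \cite{He93} bounds the essential spectral radius by $\rho$.
\end{proof}

If $\rho'\in(\rho,1)$ and the circle $|\lambda|=\rho'$ misses the spectrum of $\RR_s$, let $\Pi_{s,\rho'}$ be the spectral projection for $|\lambda|>\rho'$. It has finite rank and is holomorphic in $s$. For $\rho'$ close to $1$ it is the projection for $|\lambda|\geq1$, which we denote by $\Pi_s$.

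\begin{lemma}\label{lmInterp}
For $\Pi=\Pi_{s,\rho'}$ there are $C,\gamma>0$, locally uniform in $s$, such that $\norm{\Pi u}_H\leq C\norm{u}_1^\gamma\norm{u}_H^{1-\gamma}$.
\end{lemma}

\begin{proof}
All norms on the range of $\Pi$ are equivalent. For some $\rho''<\rho'$ and all $k\geq0$, we thus have
\[
\norm{\Pi u}_H\leq C\rho'^{-k}\norm{\RR_s^ku-\RR_s^k(1-\Pi)u}_1\leq C\rho'^{-k}\bigl(\Lambda^{2k}\norm{u}_1+\rho''^k\norm{u}_H\bigr).
\]
Optimize over $k$.
\end{proof}

\begin{lemma}\label{lmLocal}
Suppose that continuous functions $v_n\in H$ converge to $v$ in $H$, and that $\sup_J|v_n|\to0$. Then $\Pi_sv=0$.
\end{lemma}

\begin{proof}
Let $u\in H$ have compact support in the Fatou set. By normality, $|(f^n)'|$ is uniformly bounded on this support, so $\norm{\RR_s^nu}_1\to0$ by \eqref{eqWeights}. Then $\RR_s^n\Pi_su\to0$ in $L^1$, which forces $\Pi_su=0$.

Choose $\varepsilon_n\to0$ with $\varepsilon_n>\sup_J|v_n|$. The functions $v_n(1-\varepsilon_n/|v_n|)^+$ vanish near $J$, so $\Pi_s$ kills them. They are bounded in $H$ and tend to $v$ in $L^2$. Lemma~\ref{lmInterp} gives $\Pi_sv=0$.
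\end{proof}

\subsection{Spectral gap}

\begin{prop}\label{propGap}
The measure $m$ extends to a positive bounded functional on $H$ with $m\circ\RR=m$. There are $\tilde h\in H$ with $\tilde h\geq0$ and $m(\tilde h)=1$, and $\vartheta\in(\rho,1)$, such that
\begin{gather}
\norm{\RR^nu-m(u)\tilde h}_H\leq C\vartheta^n\norm{u}_H,\label{eqGap}\\
m(|u|)\leq C\norm{u}_1^\gamma\norm{u}_H^{1-\gamma},\qquad m(B(x,r))\leq Cr^\gamma,\label{eqFrostman}\\
\norm{\RR_s^nu}_H\leq C|s|\bigl(m(|u|)+\vartheta^n\norm{u}_H\bigr)\qquad\text{if }\Re(s)=s_0.\label{eqLY2}
\end{gather}
\end{prop}

\begin{proof}
Write $\Pi=\Pi_{s_0}$. Let $u$ be smooth with $m(u)=0$, so that $\RR^nu\to0$ uniformly on $J$. If $\Pi u\neq0$, then $\norm{\RR^nu}_H$ is bounded below, and a subsequence of $\RR^nu/\norm{\RR^nu}_H$ converges to a unit vector in the range of $\Pi$. This contradicts Lemma~\ref{lmLocal}. Hence $\Pi u=m(u)\tilde h$ for all smooth $u$, where $\tilde h=\Pi1$.

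If $\tilde h=0$, then $\RR^n1\to0$ in $H$, which contradicts \eqref{eqMu0} because $\RR^n1\to h>0$ on $J$. So $m$ extends to a bounded functional on $H$. By mollification, the extension is positive and is given by integration on continuous elements of $H$. Now $\RR\tilde h=\Pi\RR1=\tilde h$, and \eqref{eqGap} follows. So do $\tilde h\geq0$ and $m(\tilde h)=1$.

The first bound in \eqref{eqFrostman} is Lemma~\ref{lmInterp}. The second follows by applying it to a bump function at scale $r$, whose $H$ norm is bounded. Finally, if $\Re(s)=s_0$, then $|\RR_s^ju|\leq\RR^j|u|$. Bound $\norm{\RR^j|u|}_2$ by \eqref{eqGap} and insert this in \eqref{eqLY} to get \eqref{eqLY2}.
\end{proof}

\begin{prop}\label{propLine}
If $1$ is an eigenvalue of $\RR_s$ on $H$ for some $s=s_0+ib$ with $b\neq0$, then $\phi$ is lattice.
\end{prop}

\begin{proof}
We first show that $(\RR_s^nu)$ is equicontinuous on $J$ for smooth $u$. Let
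\[
O(x)=\lim_{\varepsilon\to0}\ \sup_n\ \operatorname{osc}\bigl(\RR_s^nu,\,J\cap B(x,\varepsilon)\bigr).
\]
This function is bounded. If $x\notin V_l$, split $\RR_s^nu$ near $x$ into the branches that have not failed by step $n$, and the rest. By Lemma~\ref{lmGood}, the first part is Lipschitz uniformly in $n$, and the second is $O(e^{-2\kappa l})$. So $O\leq Ce^{-2\kappa l}+C\chi$ for every continuous $\chi\geq0$ equal to $1$ on $V_l$. Since fibres of $f^k$ vary continuously, $O\leq\RR^kO$ for all $k$. Letting $k\to\infty$ gives $O\leq Ce^{-2\kappa l}+Cm(\chi)$. As $m$ has no atoms, $O=0$.

By \eqref{eqLY2}, the powers of $\RR_s$ are bounded on $H$. Their Ces\`aro means therefore converge to the projection onto the eigenspace of $1$. Choose a smooth $u$ whose means have a nonzero limit. By equicontinuity, a subsequence of these means converges uniformly on $J$ to some $v$ with $\RR_sv=v$. By Lemma~\ref{lmLocal}, $v\neq0$.

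Now $|v|\leq\RR|v|$, and both sides have the same $m$-integral, so they are equal on $J$. Hence $|v|$ is a multiple of $h$, and $W=v/|v|$ satisfies $e^{-ib\phi}W=W\circ f$. The class of $W$ in $\check H^1(J;\Z)$ is then fixed by $f^*$. By Lemma~\ref{lmCech}, $W=e^{i\beta}$ with $\beta\in C(J)$. So $b\phi+\beta\circ f-\beta$ takes values in $2\pi\Z$.
\end{proof}

\section{The trace formula}\label{sctTrace}

In this section we express $Z_n(s)$ through the spectrum of $\RR_s$ on $H$.

\subsection{The distance between an iterate and the identity}

\begin{prop}\label{propIdentity}
There is $C$ such that $\int[z,f^n(z)]^{-1/(Cn^3)}\,\omega(z)\leq C$ for all $n\geq1$.
\end{prop}

\begin{proof}
Let $F$ be the conjugate of $f^n$ by an arbitrary rotation of the sphere, and put $v(z)=F(z)-z$ and $t=c_1\Lambda^{-n}$, with $c_1$ small. The constants below do not depend on the rotation. The function $M(\tau)=\log\sup_{|z|\leq e^\tau}|v(z)|$ is continuous with values in $(-\infty,+\infty]$. It is convex and strictly increasing where it is finite.

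\emph{Claim.} $M(\log t)\geq-3K$, where $K=C_1n^3$ and $C_1$ is large.

Assume the claim. If $[0,F(0)]\geq\frac1{10}$, then $[z,F(z)]\geq\frac1{20}$ for $|z|\leq t$. Otherwise $v$ is holomorphic with $|v|\leq1$ on $|z|<2t$, and $[z,F(z)]\asymp|v(z)|$ there. A subharmonic function $U\leq0$ on $|z|<2$ with $\max_{|z|\leq1}U\geq-1$ satisfies $\int_{|z|\leq1}e^{-cU}\leq C$, by the Riesz representation and Jensen's inequality. Apply this to $U(z)=\log|v(tz)|/(3K)$. In both cases the integral over $|z|\leq t$ is $O(t^2)$. The proposition follows by covering the sphere with $O(t^{-2})$ such discs.

Suppose that the claim fails. Fix four distinct points $a_1,a_1',a_2,a_2'$ with $f(a_i)=f(a_i')$. For $R$ large, the disc $|z|\leq R$ contains one of the two rotated pairs, and $F$ identifies its two points. So $M(\log R)\geq\log c_0$ for a constant $c_0\in(0,1)$. Choose $\tau_1\leq\log R$ with $M(\tau_1)=\log c_0$. For $y\in[K,2K]$, define $\tau(y)$ by $M(\tau(y))=-y$, and let $\nu(y)$ be the right derivative of $M$ at $\tau(y)$. On $|z|\leq e^{\tau_1}$ we have $|v'|\leq C\Lambda^n$, so $\tau_1-\tau(y)\geq c\Lambda^{-n}$. Convexity gives
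\begin{equation}\label{eqNu}
\frac K{Cn}\leq\frac K{\log(R/t)}\leq\nu(y)\leq CK\Lambda^n,
\end{equation}
with $C$ independent of $C_1$.

Let $Y=C_2n$, where $C_2\geq1000$ is so large that $Y/(200\pi)-1>(2d-2)n$. Consider the levels $y_i=K+2Yi$ in $[K,2K]$. The ratio of the two bounds in \eqref{eqNu} is at most $e^{Cn}$. If $C_1$ is large compared with $C_2^2$, there is therefore an $i$ with $\nu(y_{i-1})\leq(1+1/Y)\nu(y_{i+1})$. Put $\tau_0=\tau(y_i)$ and $\nu=\nu(y_i)\geq Y$. The interval $[\tau(y_{i+1}),\tau(y_{i-1})]$ contains $[\tau_0-Y/\nu,\tau_0+Y/\nu]$, and the slopes of $M$ on it differ from $\nu$ by at most $\nu/Y$. Hence
\[
M(\tau_0+x/\nu)\leq M(\tau_0)+x+1\qquad\text{for }|x|\leq Y.
\]
Choose $z_0$ with $|z_0|=e^{\tau_0}$ and $\log|v(z_0)|=M(\tau_0)$. Write
\[
v(z_0e^{\xi/\nu})=v(z_0)\,e^\xi\,U(\xi).
\]
Then $U(0)=1$, and $|U|\leq e$ on $|\xi|\leq Y$. By Cauchy's estimate, $|U-1|\leq0.06$ and $|U'|\leq6/Y$ on $|\xi|\leq Y/100$.

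Put $a=|v(z_0)|z_0/|z_0|$. The equation $v(z_0e^{\xi/\nu})=-a$ reads $\xi+\log U(\xi)\in i(\alpha+2\pi\Z)$ for some real $\alpha$. By Rouch\'e's theorem, it has a solution within distance $1$ of each point of $i(\alpha+2\pi\Z)$ of modulus at most $Y/200$. This gives more than $(2d-2)n$ distinct fixed points $z=z_0e^{\xi/\nu}$ of the rational map $F+a$. At each of them,
\[
F'(z)=1-\frac{\nu a}{z_0}\,e^{-\xi/\nu}\Bigl(1+\frac{U'(\xi)}{U(\xi)}\Bigr).
\]
The number $\nu a/z_0$ is positive, and it is at most $CK\Lambda^ne^{-K}/t<1$. The factor after it is within $\frac1{10}$ of $1$. So all these fixed points are attracting. But each attracting basin contains a critical value, and $F+a$ has at most $(2d-2)n$ critical values. This contradiction proves the claim.
\end{proof}

\subsection{Periodic points and the spectrum}

\begin{theorem}[Trace formula]\label{thmTrace}
Let $\Re(s)\geq\sigma_1$, and let $\Pi$ be either $0$ or $\Pi_{s,\rho'}$. Then
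\[
\bigl|Z_n(s)-\tr(\RR_s^n\Pi)\bigr|\leq C|s|^2n^{10}\max_{0\leq j\leq n}\rho^{n-j}\norm{\RR_s^j(1-\Pi)}_H.
\]
The constant $C$ is independent of $s$ if $\Pi=0$, and locally uniform in $s$ otherwise.
\end{theorem}

\begin{proof}
We call a term \emph{negligible} if it is bounded by the right-hand side. The maximum is at least $\rho^n$, by the case $j=0$.

\emph{Step 1: the Poincar\'e--Lelong formula.} Let $G(z,a)=\frac1{2\pi}\log[z,a]$, so that $\Delta G(\cdot,a)=\delta_a-1$. The Laplacian of $z\mapsto G(z,f^n(z))$ is the fixed point divisor of $f^n$ minus $1+|(f^n)'|^2$. There are finitely many non-repelling cycles, and their multiplicities as fixed points of $f^n$ are bounded in $n$. By \eqref{eqWeights} they contribute $O(\rho^n)$, as does $\int w_n\omega$. Hence
\begin{equation}\label{eqPL}
Z_n(s)=\int\RR_s^n1\,\omega+\int G(z,f^n(z))\,\Delta w_n(z)\,\omega+O(\rho^n).
\end{equation}

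\emph{Step 2: truncation.} Let $G_a=\max\{G(\cdot,a),-n^5\}$, so that $\norm{G_a}_H\leq Cn^{5/2}$. Choose an $e^{-8n^5}$-dense set $\mathcal{N}\subseteq\hC$ with at most $Ce^{16n^5}$ points, and let $\hat a\in\mathcal{N}$ be a nearest point to $a$. Then $\norm{G_a-G_{\hat a}}_\infty\leq Ce^{-n^5}$. By Proposition~\ref{propIdentity},
\[
\int\bigl(|G(z,f^n(z))|-n^5\bigr)^+\omega\leq Ce^{-cn^2}.
\]
Since $|\Delta w_n|\leq C|s|^2e^{Cn}$, we may replace $G(z,a)$ in \eqref{eqPL} by $G_{\hat a}(z)$, where $a=f^n(z)$, with a negligible error. We then split $G_{\hat a}=(1-\Pi)G_{\hat a}+\Pi G_{\hat a}$.

\emph{Step 3: the part $(1-\Pi)G_{\hat a}$.} For $k\geq1$ put
\[
\beta_k=\Delta w_k-w_1\Delta(w_{k-1}\circ f)=(w_{k-1}\circ f)\Delta w_1+2\nabla w_1\cdot\nabla(w_{k-1}\circ f).
\]
Then $|\beta_k|\leq C|s|^2|w_k|\sum_{i<k}|(f^i)'|$, so $\norm{\beta_k}_2\leq C|s|^2k\rho^k$ by \eqref{eqWeights}. As $\Delta(u\circ f)=|f'|^2(\Delta u)\circ f$, induction gives
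\[
\Delta w_n=\sum_{j<n}w_j\,|(f^j)'|^2\,\beta_{n-j}\circ f^j.
\]
In the $j$-th term we change variables to $y=f^j(z)$. The point $a=f^{n-j}(y)$ depends only on $y$. So the contribution of $(1-\Pi)G_{\hat a}$ is at most
\[
\sum_{j<n}\Bigl\|\max_{a\in\mathcal{N}}\bigl|\RR_s^j(1-\Pi)G_a\bigr|\Bigr\|_2\,\norm{\beta_{n-j}}_2.
\]
For $U_a\in H$ and $p\geq2$, Sobolev's inequality $\norm{U}_p\leq Cp\norm{U}_H$ gives
\[
\Bigl\|\max_{a\in\mathcal{N}}|U_a|\Bigr\|_2\leq C(\#\mathcal{N})^{1/p}\,p\,\max_{a\in\mathcal{N}}\norm{U_a}_H.
\]
Taking $p=2n^5$ shows that this contribution is negligible. If $\Pi=0$, the first term of \eqref{eqPL} is negligible too, and we are done.

\emph{Step 4: the part $\Pi G_{\hat a}$.} Write $\Pi u=\sum_ie_i^*(u)e_i$, with $(e_i)$ an orthonormal basis of the range of $\Pi$. Fix $i$ and drop the index. The difference of the truncations of $G(\cdot,a)$ at the levels $-k$ and $-k-1$ has $H$ norm $O(1)$ and $L^1$ norm $O(e^{-k})$. By Lemma~\ref{lmInterp}, the limit
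\[
v(a)=\lim_{k\to\infty}e^*\bigl(\max\{G(\cdot,a),-k\}\bigr)
\]
exists uniformly in $a$, and $|v(a)-e^*(G_{\hat a})|\leq Ce^{-cn^5}$. Thus $v$ is bounded. For smooth $U$ we have $\int G(\cdot,a)\Delta U(a)\,\omega(a)=U-\int U\omega$, and the truncated integrals converge to this in $C^1$. So $v\in H$, and
\begin{equation}\label{eqPotential}
-\int\nabla v\cdot\nabla U\,\omega=e^*(U)-e^*(1)\int U\omega\qquad\text{for }U\in H.
\end{equation}
Up to a negligible error, the index $i$ contributes $\int(v\circ f^n)\,e\,\Delta w_n\,\omega$. Integrating by parts, this equals
\[
-\int(v\circ f^n)\,\nabla e\cdot\nabla w_n\,\omega+\int w_n\nabla(v\circ f^n)\cdot\nabla e\,\omega-\int\nabla(v\circ f^n)\cdot\nabla(ew_n)\,\omega.
\]
The first integral is $O(n\rho^n)$ by \eqref{eqWeights}, and the second is $O(\rho^n)$ by \eqref{eqForms}. By conformal invariance and \eqref{eqPotential}, the last term is
\[
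-\int\nabla v\cdot\nabla\RR_s^ne\,\omega=e^*(\RR_s^ne)-e^*(1)\int\RR_s^ne\,\omega.
\]
Summing over $i$ gives $\tr(\RR_s^n\Pi)-\int\RR_s^n\Pi1\,\omega$. The second term here and the first term of \eqref{eqPL} add up to $\int\RR_s^n(1-\Pi)1\,\omega$, which is negligible.
\end{proof}

\subsection{Proofs of Theorems~\ref{thmZeta} and~\ref{thmPOT}}

\begin{proof}[Proof of Theorem~\ref{thmZeta}]
By Theorem~\ref{thmTrace} and Proposition~\ref{propGap}, $Z_n(s_0)\to1$. Since $\phi>0$, it follows that $\zeta$ converges for $\Re(s)>s_0$.

Near any $s$ with $\Re(s)>\sigma_1$, choose $\Pi=\Pi_{s,\rho'}$. By Theorem~\ref{thmTrace},
\[
\mathcal{D}(s,z)=\det(1-z\RR_s\Pi)\,\exp\Bigl(-\sum_{n\geq1}\frac{z^n}n\bigl(Z_n(s)-\tr(\RR_s^n\Pi)\bigr)\Bigr)
\]
is holomorphic in $(s,z)$ for $|z|<1/\rho'$. For small $z$ it equals $\exp(-\sum z^nZ_n(s)/n)$, so the local definitions agree. Thus $\mathcal{D}(s,1)$ is a holomorphic extension of $1/\zeta$ to $\Re(s)>\sigma_1$. It vanishes exactly when $1$ is an eigenvalue of $\RR_s$. The function $\zeta$ does not depend on the normalization in Section~\ref{sctAssumptions}, so we may let $\sigma_1\downarrow s_0/2$.

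Near $s_0$ there is a simple eigenvalue $\lambda(s)$ with $\lambda(s_0)=1$ and $\lambda'(s_0)=-m(\phi\tilde h)<0$. So the pole at $s_0$ is simple. Another pole on the line forces $\phi$ to be lattice, by Proposition~\ref{propLine}. Conversely, if $\phi$ is lattice, then all $\ell(\tau)$ lie in some $a\Z$, and $\zeta$ has period $2\pi i/a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmPOT}]
Let $\Psi(T)$ be the sum of $\ell(\tau)$ over the pairs $(\tau,k)$ with $k\geq1$ and $k\ell(\tau)\leq T$. Then $-\zeta'/\zeta(s)=\int e^{-sT}\dd\Psi(T)$. If $\phi$ is not lattice, Theorem~\ref{thmZeta} and the Wiener--Ikehara theorem give $\Psi(T)\sim e^{s_0T}/s_0$. Partial summation gives $\pi(T)\sim\Li(e^{s_0T})$, as in \cite[Chapter~6]{PP90}. If $\phi$ is lattice, then $\pi$ is constant on each interval $[ka,(k+1)a)$, which is incompatible with this asymptotic.
\end{proof}

\section{The Dolgopyat cancellation estimate}\label{sctDolgopyat}

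In this section we bound $\RR_{s_0+ib}^n$ for large $b$. The phases of the inverse branches have well-spread gradients by Proposition~\ref{propNC}. We first show that the Fourier transform of $m$ is small outside a sparse set of frequencies.

\subsection{Flattening}

Regard $m$ as a measure on $E$ through the coordinate $z$, and let $q=\dim_\R E$. Fix an integer $L\geq1$ and put $\varrho_j=2^{-Lj}$. Consider a translate of the standard nested grids of half-open cubes in $E$, where the cubes of \emph{level} $j$ have side $\varrho_j$. The one containing $x$ is $Q_j(x)$. A cube $Q$ of level $j$ is \emph{$c$-diffuse} if
\[
\Bigl|\int_Qe^{i\langle\xi,x\rangle}\dd m(x)\Bigr|\leq(1-c)\,m(Q)\qquad\text{for }\xi\in E\text{ with }\varrho_j^{-1}\leq|\xi|\leq\varrho_{j+1}^{-1}.
\]
The next lemma is an elementary variant of the flattening theorem of \cite{Kh23}.

\begin{lemma}\label{lmFlat}
There is an absolute constant $C_0$, and for all $L$ and $c$ there is an integer $k$, with the following property. Let $j_1=j_0+n$ and $\varepsilon>0$. Let $Y$ be the set of $x$ for which at most $\varepsilon n$ of the cubes $Q_j(x)$, $j_0\leq j<j_1$, are not $c$-diffuse. Let $Q$ be a cube of level $j_0$ with $m(Q)>0$, and put $\nu=m|_{Q\cap Y}/m(Q)$. Then for all $y\in E$,
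\[
\nu^{*k}\bigl(B(y,\varrho_{j_1})\bigr)\leq C_0^n\,2^{4L\varepsilon n}\,(\varrho_{j_1}/\varrho_{j_0})^q.
\]
\end{lemma}

\begin{proof}
Call the level $j$ \emph{bad} for $(x_1,\dots,x_k)\in Q^k$ if more than $k/2$ of the cubes $Q_j(x_i)$ are not $c$-diffuse. Weight the measure $(m|_Q/m(Q))^{\otimes k}$ by a factor $2^{-2L}$ for each bad level in $[j_0,j)$, and let $\lambda_j$ be its image under $x_1+\dots+x_k$. Put $M_j=\sup_y\lambda_j(B(y,\varrho_j))/\varrho_j^q$. A tuple in $Y^k$ has at most $2\varepsilon n$ bad levels, and $M_{j_0}\leq\varrho_{j_0}^{-q}$. So it suffices to show that $M_{j+1}\leq C_0M_j$.

Write $\lambda_j=\lambda'+\lambda''$, where $\lambda''$ comes from the tuples for which $j$ is bad. Then $\lambda_{j+1}=\lambda'+2^{-2L}\lambda''$, and the second term contributes at most $M_j$ to $M_{j+1}$. The measure $\lambda'$ is a positive combination of convolutions $\theta=m_1*\dots*m_k$ of normalized restrictions of $m$ to cubes of level $j$, at least half of which are $c$-diffuse.

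Fix a Schwartz function $\Phi\geq0$ with $\Phi\geq1$ on the unit ball and $\hat\Phi$ supported in the unit ball. Fix a smooth $\chi$ equal to $1$ on the unit ball and supported in the ball of radius $2$. Split $\varrho_{j+1}^{-q}\Phi(\cdot/\varrho_{j+1})=\Phi_0+\Phi_1$, where $\hat\Phi_0(\xi)=\hat\Phi(\varrho_{j+1}\xi)\chi(\varrho_j\xi)$. Put $\mathcal{K}(y)=\varrho_j^{-q}(1+|y|/\varrho_j)^{-3}$. Then $|\Phi_0|\leq C\mathcal{K}$ and $\lambda'*\mathcal{K}\leq CM_j$, with absolute constants.

The function $\hat\Phi_1$ is supported in $\varrho_j^{-1}\leq|\xi|\leq\varrho_{j+1}^{-1}$, where $|\hat\theta|\leq(1-c)^{k/2}$. Therefore
\[
|\theta*\Phi_1(y)|\leq C_L\,\varrho_j^{-q}\min\bigl\{(1-c)^{k/2},\ (1+\operatorname{dist}(y,\operatorname{supp}\theta)/\varrho_j)^{-6}\bigr\}.
\]
Bound the minimum by the geometric mean. Since $\operatorname{supp}\theta$ has diameter at most $2k\varrho_j$, we get $|\theta*\Phi_1|\leq C_Lk^3(1-c)^{k/4}\,\theta*\mathcal{K}$. For large $k$ the coefficient is at most $1$. Hence $\lambda'*(\Phi_0+\Phi_1)\leq CM_j$ with $C$ absolute, which bounds the contribution of $\lambda'$ to $M_{j+1}$.
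\end{proof}

\begin{prop}\label{propFourier}
For each $\eta>0$ there is $\delta>0$ such that for all large $b$ there are a grid of cubes of side at most $b^{-2/3}$ and a set $Y\subseteq E$ with the following properties.
\begin{enumerate}
\item[(i)] $m(\{|z|\leq1\}\setminus Y)\leq b^{-\delta}$.
\item[(ii)] For each cube $Q$ of the grid with $m(Q)>0$, the set of $\xi\in E$ with $|\xi|\leq b^2$ and $\bigl|\int_{Q\cap Y}e^{i\langle\xi,x\rangle}\dd m\bigr|\geq b^{-\delta}m(Q)$ is covered by $b^\eta$ balls of radius $b^{2/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varepsilon=\eta/100$. Fix $L$ so large that $2^L>\Lambda$, $2^{4-L}<\varepsilon$, and $C_0<2^{L\varepsilon}$. Let $j_0$ and $j_1$ be the least integers with $\varrho_{j_0}\leq b^{-2/3}$ and $\varrho_{j_1}\leq b^{-2}/2$, and put $n=j_1-j_0$. For large $b$ we have $j_1\leq2n$ and $C_0^n2^{4L\varepsilon n}\leq b^{\eta/2}$. We will choose the grids and $c$, independent of $b$, so that the set $Y$ of Lemma~\ref{lmFlat} satisfies (i). In Steps 1 to 3, $z\in J$ and $|z|\leq1$.

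\emph{Step 1: the grids.} Translate the grids by a uniformly random vector in $[0,1)^q$. For fixed $z$, the events that $Q_{j+1}(z)$ touches the boundary of $Q_j(z)$ are independent, and each has probability at most $\varepsilon/4$. By Hoeffding's inequality and Fubini's theorem, some translation has the following property. For $z$ outside a set of $m$-measure $b^{-\delta}$, we have
\begin{equation}\label{eqInside}
B(z,\varrho_{j+1})\cap E\subseteq Q_j(z)
\end{equation}
for all but $\varepsilon n/2$ of the levels $j\in[j_0,j_1)$.

\emph{Step 2: expanding times.} Let $T=\lceil4\kappa^{-1}\log(1/\varrho_{j_1})\rceil$, so that $T\leq CLn$. Choose $\varepsilon'<\frac14$, independent of $b$, with $\varepsilon'T\leq\varepsilon n/2$, and take $l$ and $r$ from Lemma~\ref{lmLD} for $\varepsilon'$. Call $t$ \emph{expanding} for $z$ if $B(f^t(z),2r)$ misses $V_l$ and the backward orbit $f^t(z),\dots,f(z),z$ does not fail for this disc.

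If $X_0$ has law $\mu$, then so has $X_T$, and $X_{T-t}=f^t(X_T)$. By Lemma~\ref{lmLD}, for $z$ outside a set of $m$-measure $b^{-\delta}$, all but $\varepsilon'T$ of the times $t\in[1,T]$ are expanding. One of them is at least $T/2$, and for it $|(f^t)'(z)|\geq\varrho_{j_1}^{-1}$ by Lemma~\ref{lmGood}.

Let $C_3$ be a large constant. For $j\in[j_0,j_1)$, let $t(j)$ be the least $t$ with $|(f^{t+1})'(z)|>r/(C_3\varrho_j)$. Then $1\leq t(j)<T$ for large $b$, and
\begin{equation}\label{eqScale}
r/(C_3\Lambda\varrho_j)<|(f^{t(j)})'(z)|\leq r/(C_3\varrho_j).
\end{equation}
The times $t(j)$ are distinct because $2^L>\Lambda$. So $t(j)$ is expanding for all but $\varepsilon n/2$ levels.

\emph{Step 3: if \eqref{eqInside} holds and $t=t(j)$ is expanding, then $Q=Q_j(z)$ is $c$-diffuse, with $c$ independent of $z$, $j$, and $b$.} Let $y=f^t(z)$, and let $g$ be the branch of $f^{-t}$ with $g(y)=z$. By \eqref{eqScale}, \eqref{eqKoebe}, and the choice of $C_3$, we have $Q\subseteq g(B(y,r))$ and $g(B(y,r'))\subseteq B(z,\varrho_{j+1})$ for a fixed $r'>0$. Moreover $m(g(A))=\int_Ae^{-s_0S_t\phi\circ g}\dd m$, and the density varies by a bounded factor on $B(y,r)$, by \eqref{eqGood}. Hence
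\[
m|_Q/m(Q)\geq c'\,g_*(m|_{B(y,r')})
\]
for a fixed $c'>0$. The rescaled maps $(g-z)/\varrho_j$ are uniformly bounded on $B(y,r')$, and their derivatives at $y$ are bounded below.

Suppose that no $c$ works. Along a sequence of counterexamples, $y$ tends to some $y_\infty\in J$, the rescaled maps tend to a holomorphic $g_\infty$ with $g_\infty'(y_\infty)\neq0$, and the rescaled frequencies $\varrho_j\xi$ tend to some $\xi_\infty\in E\setminus\{0\}$. For a probability measure $\theta$ we have $1-|\hat\theta(\xi)|^2=\iint(1-\cos\langle\xi,x-x'\rangle)\,\dd\theta\,\dd\theta$. Therefore $e^{i\langle\xi_\infty,g_\infty\rangle}$ is $m$-almost everywhere constant near $y_\infty$, and $\langle\xi_\infty,g_\infty\rangle$ is constant on $J$ near $y_\infty$. If $E=\C$, this contradicts Theorem~\ref{thmCircle}. If $E=\R$, then $g_\infty$ is real on $J$, so $y_\infty$ is isolated in $J$, which is impossible.

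Steps 1 to 3 prove (i).

\emph{Step 4.} Use the grid of level $j_0$, and let $\nu$ and $k$ be as in Lemma~\ref{lmFlat}. Apply Plancherel's theorem to the convolution of $\nu^{*k}$ with a Gaussian at scale $\varrho_{j_1}$, and use $\norm{\cdot}_2^2\leq\norm{\cdot}_1\norm{\cdot}_\infty$. This gives
\[
\int_{|\xi|\leq2b^2}|\hat\nu(\xi)|^{2k}\dd\xi\leq Cb^{\eta/2}\varrho_{j_0}^{-q}.
\]
The function $|\hat\nu|$ is $C\varrho_{j_0}$-Lipschitz. If $|\xi|\leq b^2$ and $|\hat\nu(\xi)|\geq b^{-\delta}$, then the ball of radius $b^{2/3}/2$ about $\xi$ contributes at least $cb^{-(2k+2)\delta}\varrho_{j_0}^{-q}$ to the integral. A $b^{2/3}$-separated set of such $\xi$ thus has at most $Cb^{\eta/2+(2k+2)\delta}$ points. For small $\delta$ this gives (ii).
\end{proof}

\subsection{Cancellation argument}

\begin{prop}\label{propCancel}
Let $\phi$ be non-integrable, and let $K>0$. There are $A,\delta>0$ such that, for large $b$ and $n=\lceil A\log b\rceil$,
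\[
\int|\RR_{s_0+ib}^nu|\,\dd m\leq b^{-\delta}
\]
whenever $|u|\leq1$ and $u$ is $b^K$-Lipschitz on $\hC$.
\end{prop}

\begin{proof}
Put $s=s_0+ib$. It suffices to integrate over $|z|\leq1$, since the coordinate $1/z$ handles the other hemisphere. Let $\gamma$ be as in Proposition~\ref{propNC}, and apply Proposition~\ref{propFourier} with $\eta=\gamma/6$. Put $r=b^{-1/10}$ and $l=\lceil\log b\rceil$, and take $A=2+(K+1)/\kappa$.

The function $\RR_s^nu$ is bounded on $J$. By \eqref{eqFrostman} and Proposition~\ref{propFourier}~(i), we may therefore discard the complement of $Y$, and the cubes that come within $3r$ of $V_l$. Let $Q$ be a remaining cube with $m(Q)>0$. Choose $x_Q\in Q\cap J\setminus V_\infty$.

Let $\mathcal{G}$ be the set of branches of $f^{-n}$ on $B(x_Q,2r)$ that have not failed by step $n$. By Lemma~\ref{lmGood}, the other preimages contribute $O(b^{-2\kappa})$ to $\RR_s^nu$ on $Q\cap J$. For $g\in\mathcal{G}$, let $p_g$ be its $\PP_{x_Q}$-probability, and let $\xi_g\in E$ be the gradient along $E$ of $S_n\phi\circ g$ at $x_Q$. This is the corresponding value of $\Xi_n$, and $|\xi_g|\leq Cl/r$.

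For $x\in Q\cap J$ we have $|x-x_Q|\leq Cb^{-2/3}$. By \eqref{eqGood},
\[
sS_n\phi(g(x))=sS_n\phi(g(x_Q))+ib\langle\xi_g,x-x_Q\rangle+O\bigl(b^{-1/3}l/r^2\bigr),
\]
and the error is $O(b^{-1/10})$. Also $|u(g(x))-u(g(x_Q))|\leq Cb^Ke^{-\kappa n}\leq C/b$. Hence
\[
\RR_s^nu(x)=\sum_{g\in\mathcal{G}}c_g\,e^{-ib\langle\xi_g,x\rangle}+O(b^{-\delta}),\qquad|c_g|\leq Cp_g,
\]
with $c_g$ independent of $x$. The integral over $Q\cap Y$ of the squared modulus of the sum is at most
\[
C\sum_{g,g'\in\mathcal{G}}p_gp_{g'}\Bigl|\int_{Q\cap Y}e^{ib\langle\xi_g-\xi_{g'},x\rangle}\dd m\Bigr|.
\]
Fix $g'$. By Proposition~\ref{propNC}, the branches $g$ for which $b(\xi_g-\xi_{g'})$ lies in a given ball of radius $b^{2/3}$ have total probability $O(b^{-\gamma/3})$. By Proposition~\ref{propFourier}~(ii), the double sum is therefore at most $C(b^{-\delta}+b^{\eta-\gamma/3})m(Q)$. Apply the Cauchy--Schwarz inequality and sum over $Q$.
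\end{proof}

\subsection{Operator norm}

\begin{theorem}\label{thmDolgopyat}
If $\phi$ is non-integrable, there is $\varepsilon>0$ such that $\norm{\RR_{s_0+ib}^n}_H\leq C|b|^4e^{-\varepsilon n}$ for all $n\geq0$ and all large $|b|$.
\end{theorem}

\begin{proof}
By complex conjugation we may take $b>0$. Put $s=s_0+ib$. The seminorm $N(u)=m(|u|)$ on $H$ satisfies $N(\RR_su)\leq N(u)$. We use the norm $\norm{u}_b=N(u)+b^{-2}\norm{u}_H$. Let $\gamma$ be as in \eqref{eqFrostman}, put $K=1+2/\gamma$, and take $A$ and $\delta_0=\delta$ from Proposition~\ref{propCancel}.

Let $\norm{u}_b\leq1$. Let $n_0$ be the least integer with $\vartheta^{n_0}\leq b^{-3}$, and put $v=\RR_s^{n_0}u$. By \eqref{eqLY2}, $\norm{v}_H\leq Cb$. By \eqref{eqGap}, $|v|\leq\RR^{n_0}|u|\leq\tilde h+|R|$, where $\norm{R}_H\leq C/b$.

Put $M=b^{\delta_0/2}$ and $v'=v\min\{1,M/|v|\}$. Then $|v-v'|\leq(\tilde h-M)^++|R|$, and $\norm{(\tilde h-M)^+}_1\leq\norm{\tilde h}_2^2/M$. So \eqref{eqFrostman} gives $N(v-v')\leq CM^{-\gamma}+C/b$.

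Let $v''$ be a mollification of $v'$ at scale $t=b^{-2/\gamma}$. Then $\norm{v'-v''}_1\leq Ctb$ and $\norm{v'-v''}_H\leq Cb$, so $N(v'-v'')\leq Ct^\gamma b=C/b$. The function $v''/M$ is bounded by $1$ and is $b^K$-Lipschitz. With $n_1=\lceil A\log b\rceil$, Proposition~\ref{propCancel} gives $N(\RR_s^{n_1}v'')\leq b^{-\delta_0/2}$.

Altogether $N(\RR_s^{n_0+n_1}u)\leq Cb^{-\delta}$. By \eqref{eqLY2}, also $b^{-2}\norm{\RR_s^{n_0+n_1}u}_H\leq C/b$. Hence $\norm{\RR_s^{n_0+n_1}}_b\leq b^{-\delta}$ for some $\delta\in(0,1)$ and all large $b$, where $n_0+n_1\asymp\log b$. Iterate this. The remaining factor has $\norm{\RR_s^j}_H\leq Cb$ by \eqref{eqLY2}, and $b^{-2}\norm{\cdot}_H\leq\norm{\cdot}_b\leq C\norm{\cdot}_H$. The theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thmError}}

\begin{proof}
We first show that \eqref{eqError} holds when $\phi$ is non-integrable. By Theorem~\ref{thmDolgopyat} and Theorem~\ref{thmTrace} with $\Pi=0$, there is $\varepsilon>0$ such that
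\[
|Z_n(s_0+ib)|\leq C|b|^6e^{-2\varepsilon n}
\]
for all $n$ and all large $|b|$. For $\Re(s)\geq0$ we have the trivial bound $|Z_n(s)|\leq d^n+1$. Apply the two-constants theorem on the two halves of the disc of radius $s_0$ about $s_0+ib$. It gives $\varepsilon_0>0$, independent of $n$ and $b$, such that
\[
|Z_n(s)|\leq C|\Im(s)|^6e^{-\varepsilon n}\qquad\text{for }|\Re(s)-s_0|\leq2\varepsilon_0\text{ and large }|\Im(s)|.
\]
So $\log\zeta=\sum Z_n/n$ is holomorphic and $O(|\Im(s)|^6)$ in this region. By Cauchy's estimate, $\zeta'/\zeta$ obeys the same bound for $\Re(s)\geq s_0-\varepsilon_0$ and large $|\Im(s)|$.

In particular $\zeta$ is not periodic, so $\phi$ is not lattice. By Theorem~\ref{thmZeta}, after decreasing $\varepsilon_0$, the only pole of $\zeta'/\zeta$ in $\Re(s)\geq s_0-\varepsilon_0$ is $s_0$.

The rest is standard; compare \cite[Section~3]{PS98}. Convolve the function $\Psi$ from the proof of Theorem~\ref{thmPOT} with a smooth bump of width $\eta$, apply Laplace inversion, and move the contour to $\Re(s)=s_0-\varepsilon_0$. As $\Psi$ is increasing, we get
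\[
\Psi(T)=e^{s_0T}/s_0+O\bigl(\eta e^{s_0T}+\eta^{-8}e^{(s_0-\varepsilon_0)T}\bigr).
\]
Take $\eta=e^{-\varepsilon_0T/9}$. The pairs $(\tau,k)$ with $k\geq2$ contribute $O(Te^{s_0T/2})$ to $\Psi(T)$. Partial summation now gives \eqref{eqError}.

Together with Theorem~\ref{thmIntegrable}, this proves (iii) and the ``if'' part of (ii). If $J$ is connected, a continuous function on $J$ with null range is constant, so the ``if'' part of (i) follows from (iii).

Finally, suppose that $\phi$ is co-homologous to a locally constant function. That function takes finitely many values, and an orbit with $\ell(\tau)\leq T$ has period $O(T)$. So the lengths up to $T$ take only $O(T^C)$ distinct values. If \eqref{eqError} held, every jump of $\pi$ in $[0,T]$ would be $O(e^{(s_0-\delta)T})$, where we may take $\delta<s_0$, because the main term is continuous. Then $\pi(T)=O(T^Ce^{(s_0-\delta)T})$, which contradicts \eqref{eqError}. This proves the ``only if'' parts of (i) and (ii).
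\end{proof}

\end{document}
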